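# The driven random field Ising model: no global avalanche in the plane, and the switching field in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ding, Yang and Zhuang showed that in the zero-temperature Glauber evolution of the random field Ising model with weak disorder $\epsilon$, in dimensions $d=2,3$, most spins flip near the field $c_d=2\sqrt d/(1+\sqrt d)$. They asked whether this holds for $d\ge4$, and whether the spins flip simultaneously. We prove that for $d=2$ there is no global avalanche at any $\epsilon>0$. We also prove that for every $d\ge2$ most spins flip at $c_d+\frac{d-1}{2\sqrt d}\epsilon^2\log\frac1\epsilon+O(\epsilon^2)$. For this we show that the critical scaling of polluted bootstrap percolation is $q\asymp p^d$ in every dimension, with no logarithmic correction.

## 1. Introduction

### The models

Give each site $v$ of $\mathbb Z^d$, or of a torus, a threshold $r_v\in\{0,\dots,2d+1\}$. Start with no infected sites, and repeatedly infect every site $v$ that has at least $r_v$ infected neighbours. The final infected set does not depend on the order of updates, and it shrinks when thresholds are raised. A site is a *seed* if $r_v=0$ and *frozen* if $r_v=2d+1$.

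Let $(h_v)$ be i.i.d. standard Gaussians. In the *Glauber evolution* of [DYZ], the set of plus spins at field $M$ is the final set $F(M)$ for the thresholds
$$r_v(M)=\big\lceil d-(M+\epsilon h_v)/2\big\rceil,\qquad\text{truncated to }[0,2d+1]$$
(see [DYZ, §5]). The flip time of $v$ is $\tau_v=\inf\{M:v\in F(M)\}$. The *avalanche* at $M$ is $\{v:\tau_v=M\}$. Let $\mathcal A_N$ be the size of the largest avalanche on the torus of side $N$. A *global avalanche* is one containing a positive fraction of all sites.

In *polluted bootstrap percolation* with threshold $r$, the thresholds are independently $0$, $2d+1$ or $r$, with probabilities $p$, $q$ and $1-p-q$. Let $p_c(q)$ be the critical $p$ for the existence of an infinite infected cluster. The *modified* rule requires infected neighbours along $r$ different axes.

### Previous results

**The switching field.** Theorem 1.3 of [DYZ] says that $\tau_0\to c_d$ in probability as $\epsilon\to0$ when $d=2,3$. For $d\ge4$ it gives only the lower bound. The upper bound is their Problem 5.3.

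**Avalanches.** Problem 5.4 of [DYZ] asks whether there is a global avalanche for small $\epsilon$. To our knowledge, the only rigorous result is that there is none for large $\epsilon$. For $d=2$ the physics literature is divided. The simulations of [SJK] suggested a transition at $\epsilon\approx0.54$, while [G] argues that planar depinning is always percolation-like; see also [HRS].

**Polluted bootstrap percolation with $r=d$.** The final density tends to $1$ if $d=2$ and $q\le cp^2$ [GM], or if $d=3$ and $q=o(p^3/\log^3(1/p))$ [GHS]. In the other direction we have the following result, which we use for our lower bounds.

**Theorem A** ([DYZ, Theorem 1.4 and Remark 4.11]). *There is $C_*=C_*(d)$ with the following property. Let the thresholds be independently $0$, $d+1$ or $d$ with probabilities $p$, $q$ and $1-p-q$, where $q\ge C_*p^d$. Then the probability that the origin is infected tends to $0$ as $p\to0$, and for small $p$ there is a.s. no infinite infected cluster.*

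Morris [M] conjectured that $p_c(q)=0$ for $r<d$ and small $q$. This is proved for $r=2$ in [GH]. Ding, Yang and Zhuang also state the conjecture $p_c(q)=q^{1/d+o(1)}$ for $r=d$. They report that Gravner, Hartarsky, Holroyd, Sivakoff and Szabó are preparing proofs of both conjectures. We have not seen that work.

### New results

**Theorem 1.** *Let $d=2$ and let $\epsilon>0$ be arbitrary. There are $c,C>0$, depending only on $\epsilon$, such that:*

- *(a) $\mathbb P\big(\mathcal A_N\le CN^2(\log N)^{-c}\big)\ge1-N^{-100}$ for all $N\ge3$.*
- *(b) On $\mathbb Z^2$, $\mathbb P(|\tau_0-M|<\delta)\le C(\log\frac1\delta)^{-c}$ for all $M$ and all $\delta<\frac12$. In particular, the magnetization is continuous in $M$.*
- *(c) On $\mathbb Z^2$, almost surely every avalanche is finite.*

**Theorem 2.** *For every $d\ge2$ there is $C=C(d)$ such that, on $\mathbb Z^d$,*
$$\lim_{\epsilon\to0}\mathbb P\Big(\Big|\tau_0-c_d-\frac{d-1}{2\sqrt d}\,\epsilon^2\log\frac1\epsilon\Big|\le C\epsilon^2\Big)=1.$$

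Theorem 1 settles Problem 5.4 of [DYZ] in the plane. Theorem 2 settles Problem 5.3, and it sharpens their Theorem 1.3 even for $d=2,3$. It rests on the next result.

**Theorem 3.** *For every $d\ge2$ there is $c_*>0$ with the following property. Consider i.i.d. thresholds with*
$$\mathbb P(r_v=0)>0,\qquad \mathbb P(r_v\le d-1)=p,\qquad \mathbb P(r_v\ge d+1)\le c_*p^d .$$
*Uniformly over such laws, the probability that the origin is infected tends to $1$ as $p\to0$, and for small $p$ there is a.s. an infinite infected cluster.*

With Theorem A this gives $p_c(q)\asymp q^{1/d}$ for $r=d$. That removes the logarithm of [GHS] for $d=3$, and it is stronger than the announced $q^{1/d+o(1)}$. The absence of a logarithm is specific to the standard rule: the planar modified rule has one [GHLS].

Our method also proves Morris's conjecture. In view of the announcement above, we claim no priority for this statement.

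**Theorem 4.** *Let $1\le r<d$, with the standard or the modified rule. If $q$ is small enough, depending only on $d$, then for every $p>0$ the origin is infected with probability at least $1-C(d)q$, and there is a.s. an infinite infected cluster.*

We do not decide whether a global avalanche occurs for $d\ge3$, and we do not expect the rate in Theorem 1 to be optimal.

Besides Theorem A and standard tools, such as Harris's inequality, we use one external result.

**Theorem B** ([KT, Theorem 1]). *For each $\lambda\ge1$ there is an increasing homeomorphism $\psi_\lambda$ of $[0,1]$ with the following property. For any positively associated bond percolation on $\mathbb Z^2$ that is invariant under the lattice symmetries, the probability of crossing $[-\lambda n,\lambda n]\times[-n,n]$ the long way is at least $\psi_\lambda$ of the probability of crossing it the short way.*

Section 2 proves Theorem 1. Sections 3–5 are independent of it.

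## 2. No global avalanche in the plane

Until §2.3 the thresholds are i.i.d., and seeds and frozen sites each have density at least $\rho>0$. Constants depend only on $\rho$.

We view sites as closed unit squares with integer corners, called *cells*. Paths and clusters of cells refer to sharing a side. Two sets *touch* if they intersect as closed subsets of the plane. Let $\Lambda_n$ be the set of cells in $[-n,n]^2$.

For a finite set $\Lambda$, let $F^-_\Lambda$ be the final set in $\Lambda$ when the outside is kept healthy, and $F^+_\Lambda$ the final set when the outside is kept infected. Inside $\Lambda$, the final set of any larger system lies between the two. We will show that the boundary condition is forgotten.

**Proposition 5.** $\mathbb P(0\in F^+_{\Lambda_n}\setminus F^-_{\Lambda_n})\le C(\log n)^{-c}$ *for $n\ge2$.*

### 2.1 Screens, droplets and walls

**Screens.** Let $\mathbb A=\Lambda_{400w}\setminus\Lambda_w$. A *screen at scale $w$* is a subset of $\mathbb A$ that meets every path from $\Lambda_w$ to the outside of $\Lambda_{400w}$, and is either contained in $F^-_{\mathbb A}$ or disjoint from $F^+_{\mathbb A}$. Its existence depends only on the thresholds in $\mathbb A$.

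Put $\Delta=F^+_{\Lambda_n}\setminus F^-_{\Lambda_n}$. If $400w\le n$, a screen is disjoint from $\Delta$ by monotonicity. Also, every cluster of $\Delta$ is adjacent to the outside of $\Lambda_n$, since otherwise its first infected cell would have used only neighbours in $F^-_{\Lambda_n}$. Hence
$$\text{a screen at a scale }w\le n/400\text{ implies }0\notin\Delta. \tag{1}$$

**Droplets.** A *droplet* is a finite connected set $H$ with $F^-_H=H$. Let $\theta(w)$ be the probability that $\Lambda_w$ meets a droplet of $\ell^\infty$-diameter in $[w,2w]$. As in [AL], any cluster of $F^-_\Lambda$ of diameter at least $w$ contains such a droplet: infect its cells one at a time, and stop when a cluster of diameter at least $w$ first appears.

**Walls.** Consider an oriented walk along sides of cells. Each step has a left cell and a right cell. The walk is a *wall relative to* a set $F$ of cells if every left cell $v$ satisfies
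$$\#\{\text{sides of }v\text{ that are shared with a cell of }F\text{, or traversed with }v\text{ on the left}\}<r_v .$$
Thus a wall withstands infection from its right. The property survives deleting steps, shrinking $F$, or raising thresholds.

Let $a(n)$ be the probability that some wall relative to $F^-_{\Lambda_{3n}}$ starts in $[-n,n]^2$ and ends at its first visit to $\partial[-2n,2n]^2$. This event depends only on the thresholds in $\Lambda_{3n}$.

**Lemma 6.** *If $4\mid w$ and $\theta(w)\ge\eta$, then there is a screen at scale $w$ with probability at least $c(\eta)>0$.*

*Proof.* Declare the bond between two adjacent cells open if they lie in a common droplet of diameter at most $2w$. This process is invariant and monotone in the thresholds, hence positively associated.

A droplet counted by $\theta(w)$ crosses one of boundedly many $100w\times w/2$ rectangles the short way. By Theorem B and Harris's inequality, with probability at least $c(\eta)$ there is an open circuit around the origin in $\Lambda_{52w}\setminus\Lambda_{48w}$. The droplets involved lie in $\mathbb A$, so the circuit lies in $F^-_{\mathbb A}$. ∎

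**Lemma 7.** *There is an absolute constant $c_0>0$ such that $a(n)<c_0$ implies $\theta(w)\ge1/64$ for all $w\ge e^{Cn^2}$.*

*Proof.* A wall counted by $a(100n)$ visits the boundaries of $[-120n,120n]^2$ and $[-160n,160n]^2$. Near these two visits it realizes two independent translates, by vectors in $n\mathbb Z^2$, of the event defining $a(n)$. So $a(100n)\le C'a(n)^2$ with $C'$ absolute.

Put $n_j=100^jn$. For small $c_0$ we get $\sum_ja(n_j)\le2c_0$. Hence, with probability at least $1/2$, there is no $j\ge0$ and no $x\in n_j\mathbb Z^2\cap[-301n_j,301n_j]^2$ for which the translate by $x$ of the event defining $a(n_j)$ occurs.

On this event, turn all cells of $\Lambda_{3n}$ into seeds. We claim that for any finite $\Lambda\supset\Lambda_{3w}$, their cluster in the new $F^-_\Lambda$ has diameter at least $w$. Suppose not. Its outer boundary, traversed clockwise, is then a wall relative to the new $F_\Lambda^-$. Its left cells have unchanged thresholds, so it is also a wall relative to the old $F^-_{\Lambda'}$ for every $\Lambda'\subset\Lambda$.

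Let $t\in[3n,w]$ be the maximal $\ell^\infty$-distance of this wall from the origin, and choose $j$ with $3n_j\le t<300n_j$. From its farthest point the wall travels distance at least $3n_j$. This realizes one of the excluded events, which proves the claim.

Now $\Lambda_w$ contains $k=\lfloor w/3n\rfloor^2$ disjoint translates of $\Lambda_{3n}$. Each consists of seeds with probability $\pi\ge\rho^{36n^2}$. Choose one uniformly at random and turn it into seeds. The new law has density $Z/(k\pi)$ with respect to the old, where $Z\sim\mathrm{Bin}(k,\pi)$ counts the translates consisting of seeds. So the total variation distance is at most $\frac12(k\pi)^{-1/2}\le\frac14$.

Thus, under the original law, $F^-_{\Lambda_{4w}}$ has a cluster of diameter at least $w$ with probability at least $1/4$. It follows that $16\theta(w)\ge1/4$. ∎

The main step is a Russo–Seymour–Welsh estimate for walls.

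**Lemma 8.** *There are $\eta\in(0,1/64]$ and $c>0$ such that, if $a(100w)\ge c_0$ and $\theta(w)<\eta$, then there is a screen at scale $w$ with probability at least $c$.*

*Proof of Proposition 5.* Consider the scales $w=400^j$, $j\ge1$, whose screen events are independent. Let $w_*\le\infty$ be the first with $a(100w_*)<c_0$. By Lemmas 6–8,
$$\text{every scale outside }[w_*,e^{Cw_*^2}]\text{ has a screen with probability at least }c. \tag{2}$$
Let $n$ be large. If $w_*>(\log n)^{1/3}$, use the scales up to $(\log n)^{1/3}$. Otherwise use those between $\exp(C(\log n)^{2/3})$ and $n/400$. In both cases there are at least $c\log\log n$ of them, and (1) finishes the proof. ∎

### 2.2 Proof of Lemma 8

We adapt the classical exploration and reflection argument of Russo, Seymour and Welsh. Gluing by local modification is in the spirit of [DST], and the use of arches follows [KT, Lemma 1]. The additional difficulties are that walls are oriented and that they depend on the thresholds non-locally.

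Work on the torus $\mathbb T$ of side $10^5w$. This does not change the probability of a screen, and no figure below wraps around. Let $F$ be the final set on $\mathbb T$. Walls are relative to $F$ unless stated otherwise, so their left cells are not in $F$.

The existence of a wall of prescribed shape is increasing in the thresholds. Its probability is invariant under translations, rotations, and *reflections followed by reversal of the walk*.

Let $\mathcal E$ be the event that all clusters of $F$ have diameter less than $w$. Then $\mathbb P(\mathcal E^c)\le10^{10}\theta(w)$. Put $c_1=c_0/(8\cdot400^2)$, and choose $\eta$ so that $\mathbb P(\mathcal E^c)\le c_1/4$.

From now on lengths are in units of $w$, and $x$ is the horizontal coordinate. A *window* is a boundary segment of length $1$ with integer endpoints. An event is *likely* if its probability is at least a positive constant depending only on $\rho$.

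**Step 1: canonical walls.** Let $Q$ be a rectangle and $I,J$ disjoint closed arcs of $\partial Q$. Let $A,B$ be the complementary arcs, with $I,A,J,B$ in counterclockwise order. A wall is *in $Q$* if its left cells are. Let $W(Q;I,J)$ be the event that there is a wall in $Q$ from $I$ to $J$.

Starting from $F$, infect a cell $v$ of $Q$ whenever at least $r_v$ of its sides lie on $A$ or are shared with infected cells. Call the result $U$. Let $V$ be the union of the clusters of $U\cap Q$ that have a side on $A$. Each newly infected cell has a side on $A$ or an earlier newly infected neighbour, so $U\setminus F\subset V$. Since this process has stopped, we have:

> (3) A walk is a wall if each of its steps has its left cell in $Q\setminus U$, and either lies on $A$ or has its right cell in $U$.

*Claim: on $W(Q;I,J)$, no cell of $V$ has a side on $B$.* Take a wall $\gamma$ in $Q$ from $I$ to $J$. Close it up along $\partial Q$ through $B$, and let $\Omega$ be the set of cells with positive winding number. Then $\Omega$ contains every cell of $Q$ with a side on $B$.

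If a side of $v\in\Omega$ lies on $A$ or is shared with $Q\setminus\Omega$, then $\gamma$ traverses it with $v$ on the left. So no cell of $\Omega\setminus F$ can be the first to become infected, and $U\cap\Omega=F\cap\Omega$. A cluster of $V$ could enter $\Omega$ only at a left cell of $\gamma$, and such a cell is not in $F$. Hence $V\cap\Omega=\emptyset$, which proves the claim.

The oriented boundary of $Q\setminus V$ has equal in-degree and out-degree at every vertex. By the claim it contains $B$, directed from $J$ to $I$. Its edges outside $I\cup J\cup B$ therefore contain a path from $I$ to $J$. Choose one by a fixed rule depending only on $V$. It lies in $V\cup A$, and it is a wall by (3). We call it the *canonical wall*. Its key property is:

> (4) Raising the threshold of a cell outside $U$, such as a left cell of the canonical wall, changes none of $F$, $U$, $V$ and the canonical wall.

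**Step 2: gluing.** Suppose that a set $Z$ of at most $k$ cells is defined on an event $E$, and that raising thresholds in $Z$ preserves both $E$ and $Z$. Then
$$\mathbb P(E,\text{ all cells of }Z\text{ are frozen})\ge\rho^k\,\mathbb P(E). \tag{5}$$
Indeed, $E\cap\{Z=Z_0\}$ is increasing in the thresholds in $Z_0$. Apply Harris's inequality conditionally on the other thresholds, and sum over $Z_0$.

Two intersecting walls $\gamma_1,\gamma_2$ can be *spliced* as follows.

- If they have no common left cell, switch from $\gamma_1$ to $\gamma_2$ at a common vertex.
- Otherwise, let $v$ be the first left cell of $\gamma_1$ that is also a left cell of $\gamma_2$. Follow $\gamma_1$ until just before its first step with left cell $v$. Then walk counterclockwise around $v$, and follow $\gamma_2$ from just after its last step with left cell $v$.

The two retained pieces have no common left cell. So the result is a wall, provided in the second case that $v$ is frozen.

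Applying this to canonical walls, and using (4), (5) and Harris's inequality, we obtain:

> **Gluing.** Suppose that $W(Q_1;I_1,J_1)$ and $W(Q_2;I_2,J_2)$ are likely and that any two walls realizing them intersect. Then a wall in $Q_1\cup Q_2$ from $I_1$ to $J_2$ is likely.

**Step 3: an arch suffices.** An *arch* is an event $W(Q;I,J)$ where $Q$ has height $100$ and $I,J$ are windows on its bottom side at distance at least $3$. Suppose that an arch is likely.

Translate it by $2$ in the direction from $I$ to $J$. The endpoints of the two copies interlace, so gluing gives a likely arch that is longer by $2$. After boundedly many repetitions, a lengthwise crossing of an $800\times100$ rectangle by a wall is likely. By rotation this holds in all four directions.

Consider the ring $[-400,400]^2\setminus(-300,300)^2$, made of four rectangles $Q_1,\dots,Q_4$ that overlap in the corner squares. It is likely that all four have lengthwise crossings oriented counterclockwise around the ring. Consecutive canonical walls meet in the corner squares, so pieces of them form a closed walk winding once around the origin.

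Splice consecutive pieces in turn. Each splice changes the walk by a loop in $Q_j\cup Q_{j+1}$, so the winding number is unchanged. It asks for at most one frozen cell, which lies in $Q_j\cap Q_{j+1}$ and outside all four sets $U$. By (4) and (5), a closed wall of winding number $1$ in the ring is likely. It contains a simple counterclockwise cycle around the origin.

In the same way, a clockwise wall cycle in $[-200,200]^2\setminus(-100,100)^2$ is likely. By Harris's inequality it is likely that both cycles exist. Let $\Omega\subset\mathbb A$ be the region between them. Each $v\in\Omega\setminus F$ has fewer than $r_v$ neighbours outside $\Omega\setminus F$. So $\Omega\setminus F$ is disjoint from $F^+_{\mathbb A}$. It contains the left cells of the outer cycle, and hence is a screen.

**Step 4: reflection.** Let $Q$ have height $100$ and midline $x=t$, with $t$ an integer. Let $I\subset\{x\le t-2\}$ be a bottom window that contains no corner of $Q$.

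> **Reflection.** If a wall in $Q$ joining $I$ and $\partial Q\cap\{x\ge t+2\}$, in either direction, is likely, then an arch is likely.

To see this, use the pigeonhole principle to fix the direction and a window $J$ containing the other endpoint. If $J$ is on the bottom, we have an arch. Otherwise $I,J$ interlace with their mirror images $\bar I,\bar J$. Gluing the event with its reflected reversal gives a wall between $I$ and $\bar I$. The statement also holds with left and right exchanged.

**Step 5: an arch is likely.** On $\mathcal E$, the set $F$ agrees near $[-200,200]^2$ with the final set generated inside $[-300,300]^2$. So the hypothesis $a(100w)\ge c_0$ gives a wall from $[-100,100]^2$ to $\partial[-200,200]^2$ with probability at least $c_0/2$.

By symmetry and the pigeonhole principle, a $400\times100$ rectangle has a bottom window $I$ and a top window $J$ such that it contains a wall from $I$ to $J$ with probability at least $c_1$.

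If the horizontal distance between $I$ and $J$ is at least $4$, widen the rectangle so that its midline separates them, and apply Step 4. Otherwise, translate so that $I=[8,9]\times\{0\}$ and $J\subset\{4\le x\le13\}$. With $Q=[-500,500]\times[0,100]$ we have $\mathbb P(W(Q;I,J))\ge c_1$.

*Case 1: with probability at least $c_1/2$ there is a wall from $I$ to $J$ in $Q\cap\{x\ge-3\}$.* Stop this wall when it first reaches the top or the right side of the square $[-3,97]\times[0,100]$. If reaching the top is likely, then by rotation so is a left-to-right crossing of the square, and we glue the two. Either way, a wall in the square from $I$ to the right side is likely, and Step 4 applies.

*Case 2: otherwise.* Then, with probability at least $c_1/4$, both $W(Q;I,J)$ and $\mathcal E$ occur and the canonical wall reaches $\{x=-3\}$. Let $D\supset V$ be the union of the clusters of $U$ that meet $V$. On this event:

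- (i) $D\cup A$ contains a curve $\Gamma$ in $Q$ from $I$ to $\{x=-3\}$;
- (ii) $(D\cup A)\cap\partial Q\subset\{x\ge2\}$.

For (ii), note that $V$ meets $\partial Q$ only in $I\cup A\cup J\subset\{x\ge4\}$. Every cell of $D\setminus V$ lies in a cluster of $F$ that is attached to $V$ across $\partial Q$, and on $\mathcal E$ such a cluster has diameter less than $1$.

Fix a value $D_0$ that $D$ takes on this event, and let $I'=[-3,-2]\times\{0\}$. Let $G$ be the event that there exist

- a frozen cell $v\in Q\setminus D_0$ touching $D_0\cup A$, and
- a wall in $Q$ relative to $F^-_{\mathbb T\setminus D_0}$, joining $I'$ and a corner of $v$ in either direction, none of whose left cells touches $D_0\cup A$.

The wall may have no steps. The event $G$ is increasing and depends only on the thresholds outside $D_0$. We prove three facts about it.

*First, $\mathbb P(G)\ge\rho c_1/2$.* The rectangle $Q'=[-403,398]\times[0,100]$ and the window $I'$ are symmetric about $x=-5/2$. With probability at least $c_1$, there is a canonical wall in $Q'$ from $I'$ to the top. By (i), it must meet $\Gamma$ or the mirror image of $\Gamma$.

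So, after reflecting and reversing if necessary, with probability at least $c_1/2$ we have a wall with one end in $I'$ that meets $\Gamma$ and is unchanged when thresholds of its left cells are raised. Counting from $I'$, let $v$ be its first left cell that touches $D_0\cup A$. This cell has a corner on $I'$ or on the preceding left cell, so $v\notin D_0$. If $v$ is frozen then $G$ occurs, because $F^-_{\mathbb T\setminus D_0}\subset F$. Now apply (5).

*Second, $\mathbb P(\{D=D_0\}\cap G)\ge\mathbb P(D=D_0)\,\mathbb P(G)$.* The cells of $D$ are infected using only $A$ and other cells of $D$. Raising thresholds outside $D$ therefore keeps them infected, and it can only shrink $U$. So $\{D=D_0\}$ is increasing in the thresholds outside $D_0$. Apply Harris's inequality conditionally on the thresholds inside $D_0$.

*Third, on $\{D=D_0\}\cap G$ there is a wall in $Q$ joining $I'$ and $\partial Q\cap\{x\ge2\}$.* On this event $F\setminus D_0$ is a union of clusters of $F$, so it equals $F^-_{\mathbb T\setminus D_0}$. The wall given by $G$ has no left cell adjacent to $D_0$, so it is a wall relative to $F$.

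If $v$ touches $D_0\cup A$ at a point of $\partial Q$, extend the wall around $v$ to that point. Otherwise $v$ touches a cluster $H$ of $D_0\cap Q$, and $H$ touches $\partial Q$ by the definition of $D$. The wall connects the interior of $v$ to the outside of $Q$ while avoiding $H$. So the contact point lies on the outer boundary of $H$.

Extend the wall around $v$, and then along this outer boundary with $H$ on the right, until it first reaches $\partial Q$. If the wall is directed towards $I'$, make this extension backwards. The last piece is a wall by (3). Its left cells touch $D_0$, so they differ from those of the first piece. Since $v$ is frozen, the whole walk is a wall. By (ii), its new endpoint lies in $\{x\ge2\}$.

Summing over $D_0$, such a wall exists with probability at least $\rho c_1^2/8$. Step 4, with $t=0$, gives a likely arch. This proves Lemma 8. ∎

### 2.3 Proof of Theorem 1

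Choose $M_1$ so that for $|M|>M_1$ either the seeds or the frozen sites have density at least $0.999$. By counting paths, these sites form a screen at each scale with probability at least $1/2$. For $|M|\le M_1$ we can take $\rho=\rho(\epsilon)$. So (2) and Proposition 5 hold uniformly in $M\in\mathbb R$.

**(b)** We may assume that $\delta$ is small. Let $n=\lfloor\delta^{-1/3}\rfloor$. If $|\tau_v-M|<\delta$, then the event
$$E_v(M)=\big\{v\in F^+_{v+\Lambda_n}(M+\delta)\setminus F^-_{v+\Lambda_n}(M-\delta)\big\}$$
occurs. The probability that some threshold in $v+\Lambda_n$ changes during $[M-\delta,M+\delta]$ is at most $Cn^2\delta$. Hence $\mathbb P(E_v(M))\le C(\log n)^{-c}+Cn^2\delta$, which gives (b).

**(a)** Use the same events on the torus, with $\delta=1/N$. Changing one $h_u$ changes $\sum_v\mathbf 1_{E_v(M)}$ by at most $4n^2$. By McDiarmid's inequality, this sum exceeds its mean by $N^2/\log N$ with probability at most $\exp(-N^{2/3}/(8\log^2N))$.

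Take a union bound over $M\in\delta\mathbb Z\cap[-N,N]$. All flip times lie in $[-N,N]$, except with probability $Ce^{-cN^2}$. This proves (a) for large $N$, and enlarging $C$ covers the remaining $N$.

**(c)** For fixed $M$, by (2) there are a.s. screens at infinitely many scales. Each screen is entirely plus or entirely minus. So an infinite plus cluster and an infinite minus cluster cannot coexist.

By ergodicity there is a deterministic critical value $M_p$ for the existence of an infinite plus cluster. Almost surely, plus clusters are finite at all rational $M<M_p$, and minus clusters are finite at all rational $M>M_p$. Thus $\{v:\tau_v=M\}$ can have an infinite cluster only if $M=M_p$. By (b), a.s. no site has $\tau_v=M_p$.

A finite cluster of $\{v:\tau_v=M\}$ contains a site whose threshold jumps at $M$. Otherwise its thresholds and the states of its neighbours would be constant near $M$, and its first site to flip would have flipped before $M$. Distinct sites a.s. have distinct jump times. So each avalanche is a single finite cluster. ∎

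## 3. Mobile sets

In the remaining sections, $|\cdot|$, distances and balls $B(x,R)$ refer to the $\ell^\infty$ norm unless stated otherwise. Constants depend only on $d$.

The plan is to show that one can move very freely inside the set of sites that are never infected, and that such a set cannot avoid the seeds.

Let $s\in\{\pm1\}^d$ and $1\le i\le d$. An *$(s,i)$-move of range $R$* goes from $x$ to a point $y$ such that
$$0\le s_a(y_a-x_a)\le R\ \text{ for all }a,\qquad y-x\notin\mathbb Ze_i .$$
A point $x\in T$ is *$R$-mobile in $T$* if, for all $s$ and $i$, it has such a move to a point of $T$.

We allow a sparse set of exceptions, organized in a standard hierarchy (compare [BBMS]). Let $R_0\ge1$ be an integer and put $R_j=100^jR_0$. Let $X_0\subset\mathbb Z^d$ be a translation-equivariant function of an i.i.d. field, such that $\{x\in X_0\}$ depends only on the field in $B(x,4R_0)$. Define
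$$X_{j+1}=\{x:\operatorname{diam}(X_j\cap B(x,3R_{j+1}))>20R_j\},\qquad b_j=\mathbb P(X_j\cap B(0,R_j)\ne\emptyset).$$

By induction, $\{x\in X_j\}$ depends only on the field in $B(x,4R_j)$. Covering $B(0,4R_{j+1})$ by balls of radius $R_j$ and using independence gives $b_{j+1}\le Cb_j^2$. We assume that $b_0\le1/(2C)$, so that $b_j\le b_02^{1-2^j}$.

Let $Y_j$ be the set of points within distance $25R_j$ of $X_j$, and $Y_j^+$ the set of points within distance $26R_j$. Let $Y=\bigcup_jY_j$ and $Y^+=\bigcup_jY_j^+$. Then
$$\mathbb P(0\in Y^+)\le Cb_0. \tag{6}$$

**Proposition 9.** *Let the seeds be a Bernoulli set of any density $\sigma>0$, independent of the field. Almost surely, every seed-free set $T_0$ whose points outside $X_0$ are $R_0$-mobile in $T_0$ is contained in $Y$.*

*Proof.* **Step 1: steering around the exceptions.** Put $T_{j+1}=T_j\setminus Y_j$. We show by induction that every point of $T_j\setminus X_j$ is $R_j$-mobile in $T_j$.

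Fix $x\in T_{j+1}\setminus X_{j+1}$ and $(s,i)$. If $\operatorname{dist}(x,X_j)>26R_j$, a single move in $T_j$ lands in $T_{j+1}$.

Otherwise, some $z\in X_j$ satisfies $25R_j<|x-z|\le26R_j$. The set $Z=X_j\cap B(x,300R_j)$ has diameter at most $20R_j$. So $Z\subset B(x,46R_j)$, and there is a coordinate $a$ such that $|z'_a-x_a|>5R_j$ for all $z'\in Z$.

Starting from $x$, make $(s',a)$-moves of range $R_j$ in $T_j$, where $s'$ agrees with $s$ outside coordinate $a$. At the current point $y$, take $s'_a=s_a$ if $s_a(y_a-x_a)\le R_j$, and $s'_a=-s_a$ otherwise. This keeps $0\le s_a(y_a-x_a)\le2R_j$, so we never meet $Z$. Each move increases $\sum_{b\ne a}s_b(y_b-x_b)$, so eventually $|y-x|>80R_j$.

At the first such time, make one $(s,i)$-move. The endpoint is at distance between $80R_j$ and $82R_j$ from $x$, so it lies outside $Y_j$. The total displacement is an $(s,i)$-move of range $R_{j+1}$ in $T_{j+1}$. This completes the induction.

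Now put $\xi(x)=R_j$, where $j$ is least such that $B(x,R_m)\cap Y_m=\emptyset$ for all $m\ge j$. Then
$$\text{every }x\in T_\infty:=T_0\setminus Y\text{ is }\xi(x)\text{-mobile in }T_\infty. \tag{7}$$

Call a function *negligible* if it decays faster than every power; the rate may depend on all parameters. Define $\xi_u$ like $\xi$, but ignoring the levels $m$ with $60R_m>u$. Then $\xi_u(x)$ depends only on the field in $B(x,u/2)$. Both $\mathbb P(\xi(0)>u)$ and $\mathbb P(\xi(0)\ne\xi_u(0))$ are negligible in $u$.

**Step 2: $T_\infty$ is empty.** We adapt Schonmann's induction on dimension [S]. A *$k$-box of size $n$* is a product of $d$ integer intervals, of which $k$ have $n$ or $n+1$ elements and the others have one. The $k$ long directions are called *free*.

A *trap* in a $k$-box $\Lambda$ is a nonempty seed-free set $T\subset\Lambda$ with the following property. Whenever $x\in T$ and $s$ satisfy $x+s_a\xi(x)e_a\in\Lambda$ for all free $a$, the point $x$ has an $(s,i)$-move of range $\xi(x)$ in $T$ for every $i$.

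Let $f_k(n)$ be the largest probability that a $k$-box of size $n$ contains a trap. By (7), if $T_\infty\neq\emptyset$ then every large cube around the origin contains a trap. So it suffices to prove that $f_k$ is negligible for all $1\le k\le d$.

For $k=1$, take $i$ to be the free direction. If $\xi\le(n-1)/2$ on $\Lambda$, there is no trap. So $f_1$ is negligible.

Let $k\ge2$, and let $T$ be a trap in a $k$-box $\Lambda$. Suppose that $T$ misses a $k$-box $\Lambda'\subset\Lambda$ of size $t$, and let $L\subset\Lambda$ be the layer adjacent to one face of $\Lambda'$. *If $T\cap L$ is nonempty, then it is a trap in $L$.* Indeed, suppose that $x$ and $s$ satisfy the hypothesis for $L$. Then $\xi(x)\le t$. After resetting the sign normal to $L$ to point into $\Lambda'$, they satisfy the hypothesis for $\Lambda$. The resulting move lands in $T\cap(\Lambda'\cup L)=T\cap L$.

Any cube in $\Lambda$ can be grown to $\Lambda$ one layer at a time, always extending a shortest side. This uses at most $k$ layers of each size. If $T$ misses the cube and none of these layers contains a trap, then $T$ is empty, which is a contradiction.

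By induction, choose $m$ with $k\sum_{t\ge m}f_{k-1}(t)\le1/2$. Let $\Lambda$ have large size $n$, and put $u=\lfloor\sqrt n\rfloor$. In each $k$-dimensional cube of side $u$, fix a subcube of side $m$ and a sequence of layers growing the subcube to the cube. Call the cube a *nucleus* if the subcube consists of seeds and none of these layers contains a trap. This has probability at least $\sigma^{m^k}/2$, and every trap in $\Lambda$ misses every nucleus.

The box $\Lambda$ contains at least $u/3$ cubes of side $u$ at mutual distances greater than $u$. Their nucleus events become independent when $\xi$ is replaced by $\xi_u$. So, except with negligible probability, $\Lambda$ contains a nucleus.

By induction and a union bound, except with negligible probability, no $(k-1)$-box in $\Lambda$ of size at least $u$ contains a trap. When both statements hold, $\Lambda$ has no trap. ∎

**Lemma 10.** *Let $K$ be a random set such that no point of $K\setminus X_0$ is within distance $1$ of another point of $K$. Then a.s. the complement of $K\cup Y^+$ has an infinite cluster.*

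*Proof.* A $*$-path is a sequence of sites with steps of $\ell^\infty$-length $1$. Put $U_j=K\cup\bigcup_{m<j}Y_m^+$. We claim that no $*$-path in $U_j$ goes from a point $x\notin X_j$ to distance $R_j$ from $x$. For $j=0$ this is the hypothesis.

Consider such a path at level $j+1$. Its endpoints are $100R_j$ apart and $x\notin X_{j+1}$, so one endpoint is farther than $27R_j$ from $X_j$. The piece of the path from that endpoint to distance $R_j$ lies in $U_j$. This contradicts the claim at level $j$, and the claim follows by induction.

Fix a coordinate plane. Suppose that a $*$-circuit of $K\cup Y^+$ in this plane surrounds the origin, and that its maximal distance from the origin lies in $[R_j,R_{j+1})$. By the claim, $B(0,R_{j+1})$ meets $\bigcup_{m\ge j}Y_m^+$. This has probability at most $C\sum_{m\ge j}b_m$, which is summable in $j$. So there are a.s. only finitely many such circuits, and planar duality gives the lemma. ∎

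**Proof of Theorem 4.** By monotonicity it suffices to treat the modified rule with $r=d-1$, in the following environment. Let $X_0$ be a Bernoulli set of density $2q$, and let the seeds be an independent Bernoulli set of density $\min(p,1/2)$. Freeze the points of $X_0$ that are not seeds.

Let $T_0$ be the set of sites that are never infected, and put $R_0=1$. A point of $T_0\setminus X_0$ has at least two axes along which both neighbours lie in $T_0$. So it is $1$-mobile in $T_0$. Proposition 9 gives $T_0\subset Y$. Now apply (6), with $b_0\le2\cdot3^dq$, and Lemma 10, with $K=\emptyset$. ∎

## 4. Proof of Theorem 3

Mark each site independently as *special* with probability $p/2$, as *closed* with probability $2c_*p^d$, and as a seed with probability $\sigma=\min\{\mathbb P(r_v=0),p/2\}$. The three marks are independent.

Give a site threshold $0$ if it is a seed. Otherwise give it $2d+1$ if it is closed, $d-1$ if it is special and not closed, and $d$ in the remaining case. These thresholds stochastically dominate the original ones, so it suffices to treat them.

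Let $S$ be the set of sites that are not closed and are never infected. It is seed-free, and:

> (8) Each site of $S$ has at least $d+1$ neighbours that are in $S$ or closed. A special site of $S$ has at least $d+2$.

We will find a mobile subset of $S$. The constant $c_*$ is small, $p$ is sufficiently small, and
$$m=\lceil p^{-1}\log^2(1/p)\rceil,\qquad \ell=\lceil m\log(1/p)\rceil,\qquad R_0=10(d+1)\ell,\qquad \delta=\frac1{5(d+1)} .$$

### Good points

The *weight* of a closed site $z$ is
$$\omega(z)=m\wedge\max_{e,e'}\ \min\{t\ge1:z+e+te'\text{ is special}\},$$
where $e,e'$ range over the $2d$ unit vectors. The weight of a nearest-neighbour walk is the total weight of the distinct closed sites adjacent to it.

Call $x$ *good* if the following hold, and let $X_0$ be the set of points that are not good.

- (G1) No axis-parallel line passes within distance $1$ of two closed sites of $B(x,3R_0)$.
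- (G2) Every axis-parallel segment of $m$ sites in $B(x,3R_0)$ contains a special site.
- (G3) For every $t$, every walk of length $t$ in $B(x,2R_0)$ has weight at most $m+\delta t/30$.

The set $X_0$ has the locality required in Section 3, and it is independent of the seeds.

**Lemma 11.** *If $c_*$ is small enough, then $b_0\to0$ as $p\to0$.*

*Proof.* In $B(0,4R_0)$, the condition in (G1) fails with probability at most $Cp^{2d}R_0^{d+1}$. The condition in (G2) fails with probability at most $CR_0^de^{-pm/2}$. Both bounds tend to $0$.

Suppose that (G1) holds and that some walk violates (G3). List the closed sites adjacent to the walk as $z_1,\dots,z_k$, in order of first approach. Then
$$\sum_j\omega(z_j)>m+\frac\delta{30}\Big(\sum_{j<k}|z_{j+1}-z_j|_1-2k\Big).$$

Fix such a sequence of sites. For each pair $e,e'$, the rays $z_j+e+\mathbb Ne'$ are disjoint by (G1). So the distances along them to the first special site are independent geometric variables of parameter $p/2$. Bound the maximum in $\omega$ by a sum and apply Hölder's inequality. With $\alpha=1/(32d^2)$ this gives
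$$\mathbb E\exp\Big(\alpha p\sum_j\omega(z_j)\Big)\le2^k .$$

Now apply Markov's inequality and sum over sequences. The total probability is at most
$$CR_0^d\,e^{-\alpha pm}\sum_{k\ge1}\Big(Cc_*p^d\sum_{z\in\mathbb Z^d}e^{-\alpha\delta p|z|_1/30}\Big)^{k-1}.$$
The bracket is at most $C'c_*\le1/2$, and $R_0^de^{-\alpha pm}\to0$. ∎

### Runs

We work within distance $R_0$ of a good point. Given a sign vector $s$ and an axis $i$, we define a walk in $S$, called a *run*. We describe it for $s=(1,\dots,1)$; the other cases follow by reflection.

From $y\in S$, make a *transversal* step to some $y+e_a\in S$ with $a\ne i$, if possible. Otherwise make a *forward* step to $y+e_i\in S$, if possible. If neither is possible, call $y$ a *corner*.

By (8) and (G1), a corner $y$ has exactly one closed neighbour $z$. This neighbour has the form $y+e_a$, and all $d$ sites $y-e_1,\dots,y-e_d$ lie in $S$.

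By (G1), the sites $y-te_i$ with $1\le t\le m$ have no closed neighbour. Suppose that one of them lies in $S$ and allows no transversal step. Then by (8) its other $d+1$ neighbours all lie in $S$, and it is not special. So from a corner the run can make *backward* steps in direction $-e_i$ until a transversal step is available, and it then takes that step. By (G2), this needs at most $\omega(z)$ backward steps.

Put $g(y)=\sum_{a\ne i}y_a$. This quantity increases strictly between successive corners, and at a corner caused by $z$ it equals $g(z)$ or $g(z)-1$. So each closed site causes at most two corners. Therefore:

> (9) The number of backward steps in an initial segment of a run is at most twice the weight of that segment.

We also need:

> (10) A run of $\ell$ steps has fewer than $\ell/4$ backward steps and at least one transversal step.

The first assertion follows from (9) and (G3). For the second, a corner is followed by a transversal step within $m+1$ steps. Also, there cannot be $3m$ consecutive forward steps. They would pass three special sites by (G2), one of which has no closed neighbour by (G1), and (8) gives a transversal step there.

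### Safe sites

Call a site *safe* if every walk from it of length $t$, with $1\le t\le3(d+1)\ell$, has weight at most $\delta t$.

**Lemma 12.** *If $x$ is good, then every path in $B(x,R_0)$ whose endpoints are at $\ell^1$-distance at least $\ell/3$ contains a safe site.*

*Proof.* Suppose not. Each site $y$ of the path then has a witnessing walk of some length $t_y\ge1$ and weight greater than $\delta t_y$. The closed sites counted in this weight lie in the $\ell^1$-ball of radius $2t_y$ around $y$.

By Vitali's covering lemma, some disjoint subfamily of these balls has threefold dilates covering the path. From it choose distinct balls, with centres $y_1,\dots,y_k$, such that consecutive dilates are at $\ell^1$-distance at most $1$, and the first and last dilates contain the endpoints. Put $t=\sum_jt_{y_j}$. Then $13t\ge\ell/3$.

Traverse each of the $k$ witnessing walks out and back, and move between consecutive centres along geodesics. This gives a walk in $B(x,2R_0)$ of length at most $15t$ and weight greater than $\delta t$. By (G3), $\delta t<m+\delta t/2$. This contradicts $t\ge\ell/39$ when $p$ is small. ∎

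Let $T_0$ be the set of safe sites of $S$.

**Lemma 13.** *Every good $x\in T_0$ is $R_0$-mobile in $T_0$.*

*Proof.* By symmetry take $x=0$ and $s=(1,\dots,1)$, and fix $i$. Let $H$ be the cluster of $0$ in $S\cap[0,6\ell]^d$.

*First, $H$ contains a point $y$ with $|y|\ge3\ell$.* Suppose not, and take $y\in H$ maximizing $|y|_1$. A safe site has no closed neighbour, so $0$ is not a corner and $y\ne0$.

Choose $a$ with $y_a=|y|=:t$, and run from $y$ for $t$ steps with axis $a$. This run stays in $[0,6\ell]^d$, hence in $H$. Preceded by a geodesic from $0$ to $y$, it forms a walk from $0$ of length at most $(d+1)t$. By safety and (9), it has at most $2\delta(d+1)t<t/2$ backward steps. So it increases $|\cdot|_1$, which is a contradiction.

*Second, $H$ contains a point $y$ with $g(y)\ge\ell/2$.* Suppose not. By the first part, $H$ meets the slab $\{2\ell\le y_i\le4\ell\}$. Take $y$ maximizing $g$ over the part of $H$ in this slab.

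Run from $y$ for $\ell$ steps with axis $i$. Choose the $i$-th sign to point towards the value $3\ell$, and keep the other signs positive. This run stays in $H$, so it has fewer than $\ell/2$ transversal steps. By (10), it has more forward than backward steps, so it ends in the slab. Also by (10), it increases $g$, which is a contradiction.

It follows that $H\setminus\mathbb Ze_i$ contains a path whose endpoints are at $\ell^1$-distance at least $\ell/2-1$. By Lemma 12 this path contains a safe site, which gives the required move. ∎

### Conclusion

By Lemma 11, Lemma 13 and Proposition 9, a.s. $T_0\subset Y$.

Let $x\in S$ be good. By (10), a run of $\ell$ steps from $x$ ends at $\ell^1$-distance more than $\ell/2$. By Lemma 12 it visits $T_0$, so $x\in Y^+$. Points that are not good also lie in $Y^+$.

Thus every site that is never infected is closed or lies in $Y^+$. By (6), the origin is such a site with probability at most $2c_*p^d+Cb_0$. This bound does not depend on $\sigma$, and it tends to $0$. Finally, (G1) lets us apply Lemma 10 with $K$ the set of closed sites, which gives the infinite cluster. ∎

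## 5. Proof of Theorem 2

At field $M$, put
$$p=\mathbb P(r_v\le d-1)=\mathbb P\big(h_v\ge(2-M)/\epsilon\big),\qquad q=\mathbb P(r_v\ge d+1)=\mathbb P\big(h_v<-M/\epsilon\big).$$
Seeds have positive density. As $\epsilon\to0$ and $M\to c_d$, we have $p\to0$, and the Gaussian tail asymptotics give
$$\log\frac q{p^d}=-\frac{M^2-d(2-M)^2}{2\epsilon^2}+(d-1)\log\frac1\epsilon+\kappa_d+o(1),$$
where $\kappa_d$ depends only on $d$.

The function $\frac12(M^2-d(2-M)^2)$ vanishes at $c_d$, where its derivative is $2\sqrt d$. So for fixed $t$ and
$$M=c_d+\frac{d-1}{2\sqrt d}\,\epsilon^2\log\frac1\epsilon+t\epsilon^2,$$
we obtain $\log(q/p^d)\to\kappa_d-2\sqrt d\,t$.

Take $C$ large. For $t=C$ we eventually have $q\le c_*p^d$, and Theorem 3 gives $\mathbb P(0\in F(M))\to1$. For $t=-C$ we eventually have $q\ge C_*p^d$. The thresholds then dominate those of Theorem A, so $\mathbb P(0\in F(M))\to0$. ∎

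## References

[AL] M. Aizenman, J. L. Lebowitz, Metastability effects in bootstrap percolation, *J. Phys. A* 21 (1988), 3801–3813.

[BBMS] P. Balister, B. Bollobás, R. Morris, P. Smith, Subcritical monotone cellular automata, arXiv:2203.01917.

[DST] H. Duminil-Copin, V. Sidoravicius, V. Tassion, Absence of infinite cluster for critical Bernoulli percolation on slabs, *Comm. Pure Appl. Math.* 69 (2016).

[DYZ] J. Ding, P. Yang, Z. Zhuang, Dynamical random field Ising model at zero temperature, arXiv:2410.20457.

[G] P. Grassberger, Universality of critically pinned interfaces in two-dimensional isotropic random media, *Phys. Rev. Lett.* 120 (2018), 200605.

[GH] J. Gravner, A. E. Holroyd, Polluted bootstrap percolation with threshold two in all dimensions, *Probab. Theory Related Fields* 175 (2019), 467–486.

[GHLS] J. Gravner, A. E. Holroyd, S. Lee, D. Sivakoff, Polluted modified bootstrap percolation, arXiv:2503.15746.

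[GHS] J. Gravner, A. E. Holroyd, D. Sivakoff, Polluted bootstrap percolation in three dimensions, *Ann. Appl. Probab.* 31 (2021), 218–246.

[GM] J. Gravner, E. McDonald, Bootstrap percolation in a polluted environment, *J. Stat. Phys.* 87 (1997), 915–927.

[HRS] L. X. Hayden, A. Raju, J. P. Sethna, Unusual scaling for two-dimensional avalanches, *Phys. Rev. Research* 1 (2019), 033060.

[KT] L. Köhler-Schindler, V. Tassion, Crossing probabilities for planar percolation, *Duke Math. J.* 172 (2023); arXiv:2011.04618.

[M] R. Morris, Bootstrap percolation, and other automata, *European J. Combin.* 66 (2017).

[S] R. H. Schonmann, On the behavior of some cellular automata related to bootstrap percolation, *Ann. Probab.* 20 (1992).

[SJK] D. Spasojević, S. Janićević, M. Knežević, Numerical evidence for critical behavior of the two-dimensional nonequilibrium zero-temperature random field Ising model, *Phys. Rev. Lett.* 106 (2011), 175701.
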